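\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Q}{\mathcal Q}
\newcommand{\I}{\mathcal I}

\begin{document}

\begin{center}
{\large\bf Polynomial-Time Estimation of a Multivariate Normal Distribution\\
from Data Missing at Random}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quotation}
\noindent{\it Abstract:}
The multivariate normal model with values missing at random is routinely fitted by the EM algorithm, although its likelihood can have false maxima even in the population. We give a polynomial-time estimator of the mean and covariance for an arbitrary, unknown mechanism, assuming only that a record is complete with some fixed probability $\alpha>0$. Polynomials of the data are imputed under a working covariance, which may be inconsistent. Its misspecification is absorbed by a polynomial factor fitted through a concave program. The fit yields an initial estimator from which EM converges geometrically. In dimension $d$, the required sample size and the running time are polynomial, with an exponent of order $\alpha^{-2}\log^2(2/\alpha)$ and no dependence on the condition number. The resulting estimator has Kullback--Leibler error $O(d^2/n)$ and is asymptotically efficient. We also answer the question of whether polynomial-time Gaussian estimation from information-preserving convex partitions extends to unknown covariance. Without complete records it does not, unless $\mathrm{NP}=\mathrm{RP}$.
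\end{quotation}

\section{Introduction}

Few multivariate studies obtain every measurement on every subject. In a clinical trial, earlier readings determine which visits a patient attends. In a survey, earlier answers determine which questions are asked. The standard analysis takes the full vector to be normal, takes the values to be missing at random (Rubin, 1976), and runs the EM algorithm (Dempster et al., 1977). The attraction of this model is that the reasons for missingness need not be specified. Its likelihood is not concave, however, and nothing guarantees that EM finds the right maximum. This paper asks whether the model can be estimated in polynomial time, and answers the question with a device developed for censored regression.

Existing estimators fall into three groups. Likelihood estimators have a closed form when the missing patterns are nested (Anderson, 1957). For general patterns the likelihood can be multimodal (Murray, 1977), and guarantees for EM such as those of Balakrishnan et al.\ (2017) presuppose a good start. Moment estimators are easy to compute (Lounici, 2014), but they need the missingness to be independent of the data. Inverse probability weighting allows dependence (Robins et al., 1994; Sun and Tchetgen Tchetgen, 2018). It needs a model for the mechanism, and a positive chance of a complete record at every value of the data.

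A newer literature studies such problems with the running time in view. Daskalakis et al.\ (2018) estimate a normal distribution truncated to a known set of constant probability. Unknown sets can be handled when they have a simple structure (Kontonis et al., 2019; Lee et al., 2024; Liu et al., 2026). Bhattacharyya et al.\ (2025) treat two specific censoring mechanisms. Closest to our problem is the coarse data model of Fotakis et al.\ (2021), in which only a convex set containing the observation is revealed. Polynomial-time estimators of the mean are available there (Kalavasis et al., 2025, 2026). They rely on concavity of the log-likelihood when the covariance is known, and the case of unknown covariance was left open. We know of no earlier polynomial-time estimator of both parameters under a general missing at random mechanism. Methods for truncated samples cannot supply one. If $X_1$ is always seen and the other coordinates are seen with probability $\exp(-X_1^2)$, the complete records are exactly normal, with the wrong covariance.

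A similar difficulty arises in accelerated failure time models, where the imputation algorithm of Buckley and James (1979) may fail to converge. Chiou, Kim and Yan (2012), building on Jin et al.\ (2006), deal with it in three moves. They freeze the distribution used for imputation, so that what remains to be solved is linear. They introduce a working covariance whose misspecification does not cost consistency. Finally, they start the iteration from an estimator that is both reliable and cheap to compute.

We carry these moves over to missing data. Here the covariance is itself the target, and imputing under a wrong one creates bias. We therefore freeze a working normal density and multiply it by an unknown nonnegative polynomial. The likelihood of each record is then linear in the unknown coefficients. The working covariance affects only the degree that is needed, and the complete records supply one for which the degree does not grow with the dimension. Regressing the fitted log density on quadratics returns us to the normal family, close enough to the truth for EM to finish the job.

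Several ingredients are borrowed. Squared Hermite expansions were used as densities by Gallant and Nychka (1987), and convex parametrizations by semidefinite matrices by Marteau-Ferey et al.\ (2020). Concavity of the nonparametric likelihood underlies the theory of coarsening at random (Gill et al., 1997). Our bounds for complete records follow Daskalakis et al.\ (2018), Hermite approximation for truncated data appears in Kontonis et al.\ (2019), and the local analysis of EM is in the spirit of Balakrishnan et al.\ (2017).

Section~2 sets up the model and exhibits a false maximum. Section~3 gives the estimator and its properties. Section~4 turns to coarse data and states the hardness result. Section~5 discusses what remains open, and the Appendix contains all proofs.

\section{Multivariate Normal Model with Incomplete Records}

Let $X$ be $d$-variate normal with density $p$, mean $\mu$ and nonsingular covariance $\Sigma$. In place of $X$ we see a record $O$, drawn from a Markov kernel $K(X,\cdot)$. The data are $n$ independent records. In the leading case, $O=(S,X_S)$ for a random subset $S$ of the coordinates, and the values are missing at random:
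\[
\Pr(S=s\mid X=x)=\pi_s(x_s)\qquad\text{for every } s.
\]
The functions $\pi_s$ are unknown and need only be measurable. Let $\Delta$ indicate a complete record. We assume $\Pr(\Delta=1)\ge\alpha$. This is a condition on the average, so there may be large regions from which no complete record ever comes.

For a normal density $b$, write $E_b(\cdot\mid O)$ for conditional expectation when $X$ has density $b$ and passes through the same kernel. Under missingness at random, $\pi_s$ cancels from Bayes' formula, and the conditional law is the usual normal regression under $b$. This is our only use of the assumption. If $q=bf$ is another density, then
\begin{equation}\label{eq:lr}
\frac{\mathrm d(\text{law of $O$ under } q)}{\mathrm d(\text{law of $O$ under } b)}=E_b\{f(X)\mid O\}.
\end{equation}
The EM algorithm replaces $b$ by the normal density with parameters
\begin{equation}\label{eq:em}
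\mu'=\frac1n\sum_{i=1}^nE_b(X\mid O_i),\qquad
\Sigma'=\frac1n\sum_{i=1}^nE_b(XX^\top\mid O_i)-\mu'\mu'^\top .
\end{equation}

More data do not remove false maxima. Let $d=2$, with standard margins and correlation $\rho\in(0,1)$. Reveal one coordinate chosen by a fair coin, and reveal the other only if the first lies in $[-\epsilon,\epsilon]$. These values are missing at random. The population log-likelihood is $(1-\alpha_\epsilon)M_\epsilon+\alpha_\epsilon C_\epsilon$, where $M_\epsilon$ comes from the incomplete records, $C_\epsilon$ from the complete ones, and $\alpha_\epsilon\to0$ as $\epsilon\to0$. Both functions converge uniformly on compact sets. The first involves only the margins, and its limit is maximized only at the true margins. At those margins and correlation $t$, the limit of the second is, up to a constant,
\[
-\tfrac12\log(1-t^2)-\frac{1-\rho^2}{2(1-t^2)},
\]
which has strict maxima at $t=\pm\rho$. Hence the maximizers over a small box centered at the true margins and $t=-\rho$ converge to its center. For small $\epsilon$ they are local maxima with the wrong sign of correlation.

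\section{Inference with a Working Covariance}

Let $b$ be a working normal density. Let $H(x)$ be the vector of its $N=\binom{d+m}{m}$ orthonormal Hermite polynomials of degree at most $m$. For a positive semidefinite $N\times N$ matrix $G$ with trace one, define
\[
f_G(x)=\eta+\eta|H(x)|^2/N+(1-2\eta)H(x)^\top GH(x),
\]
where $\eta$ is small. Each $bf_G$ is a density, and the first two terms keep its logarithm under control. Impute the matrix $W(O)=E_b(HH^\top\mid O)$ once for each record. By \eqref{eq:lr}, the likelihood ratio of a record is
\[
F_G(O)=\eta+\eta\tr W(O)/N+(1-2\eta)\tr\{GW(O)\}.
\]
It is affine in $G$ and does not involve the mechanism.

With absolute constants $c_1,C_1,C_2$ fixed in the Appendix, put
\[
\lambda=c_1\alpha^5,\qquad \eta=(\alpha/2)^{C_1},\qquad
m=\lceil C_2\alpha^{-2}\log^2(2/\alpha)\rceil .
\]
Divide the sample into three parts of nearly equal size and proceed as follows.
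\begin{enumerate}
\item Let $b$ be the normal density whose mean $\mu_0$ and covariance $\Sigma_0$ are the empirical ones of the complete records in the first part.
\item Find $\hat G$ that maximizes, to within $\eta$, the average of the concave function $\log F_G(O_i)$ over the second part. Put $\hat q=bf_{\hat G}$.
\item Over the complete records in the third part, fit a quadratic polynomial $\hat k$ to $\log\hat q(X_i)$ by least squares. The initial estimator is the normal density proportional to $\exp\hat k$.
\item Apply \eqref{eq:em} to the whole sample $\lceil2\lambda^{-1}\log n\rceil$ times. Call the result $\hat p$, with parameters $(\hat\mu,\hat\Sigma)$.
\end{enumerate}
If a step is undefined, return any normal density.

The density $b$ is in general inconsistent. Step~2 removes most of its bias in the law of the records, though $\hat q$ may remain inaccurate where no complete record falls. Step~3 uses $\hat q$ only where complete records do fall. There $\log\hat q$ is close to the quadratic $\log p$, and a quadratic is determined by its values on any set of positive probability.

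We count operations on real numbers, including elementary functions and standard matrix decompositions. Write $\KL(p,q)=\int p\log(p/q)$.

\begin{thm}\label{thm:main}
Assume conditions A1--A3 of the Appendix. There is an absolute constant $C$ with the following property. If $0<\delta<1$ and $n\ge\delta^{-2}(2d)^{Cm}$, the procedure takes at most $(2d)^{Cm}n\log n$ operations, and with probability at least $1-\delta$,
\[
\KL(p,\hat p)\le\frac{Cd^2}{\alpha^5\delta n}.
\]
\end{thm}

\begin{thm}\label{thm:eff}
Assume A1--A3, and fix $p$ and $K$. As $n\to\infty$, $n^{1/2}(\hat\mu-\mu,\hat\Sigma-\Sigma)$ is asymptotically normal with mean zero. Its limiting covariance is the inverse Fisher information of one record in the model where $K$ is known.
\end{thm}

Conditions A1--A3 hold for every missing at random mechanism with $\Pr(\Delta=1)\ge\alpha$. For fixed $\alpha$ and $\delta$, Pinsker's inequality shows that total variation error $\epsilon$ is reached with $\mathrm{poly}(d)+O(d^2/\epsilon^2)$ records and in polynomial time. The second term has the same order as for complete data. The degree $m$ depends on none of $d$, $\epsilon$, $\mu$, $\Sigma$ or the complexity of the mechanism.

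\section{Application to Coarse Data}

In the model of Fotakis et al.\ (2021), a partition of $\mathbb R^d$ is drawn independently of $X$, and $O$ is the cell that contains $X$. This is coarsening at random in the sense of Heitjan and Rubin (1991). The mechanism is called $\beta$-information preserving at $p$ if, for every normal density $q$,
\[
\TV(\text{law of $O$ under }p,\ \text{law of $O$ under }q)\ge\beta\,\TV(p,q).
\]
For convex cells and known covariance, this property is the basis of the polynomial-time results cited in Section~1.

Theorem~\ref{thm:main} allows unknown covariance whenever singleton cells have probability at least $\alpha$ and conditional moments on the cells are available. The next theorem shows that information preservation alone is not enough.

\begin{thm}\label{thm:hard}
Unless $\mathrm{NP}=\mathrm{RP}$, no randomized algorithm running in time polynomial in $d$ and $1/\beta$ can, for every $\beta$-information preserving mechanism with convex cells, return a normal density within total variation distance $1/10$ of $p$ with probability at least $2/3$. This remains true when the mechanism is known, each cell is an intersection of at most two halfspaces, $\mu=0$, and $\Sigma$ is diagonal with entries in $\{1,4\}$.
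\end{thm}

For these cells, conditional moments reduce to integrals in at most two dimensions. The obstacle is therefore the search among competing maxima, which is the task that Steps 1--3 perform when complete records exist.

\section{Discussion}

Theorem~\ref{thm:main} is polynomial for each fixed $\alpha$, but it is not polynomial in $1/\alpha$. We do not know whether the exponent has to grow as $\alpha$ decreases. The constants have not been optimized, and we make no claim about performance at practical sample sizes.

Theorem~\ref{thm:hard} uses cells that do not arise from missing coordinates. The complexity of the missing at random problem with no complete records is therefore still open. For cells such as boxes, the conditional moments in A3 would have to be simulated, and we have not analyzed that additional error.

\appendix
\section{Proofs}

The conditions are as follows.
\begin{enumerate}
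\item[A1:] The pairs $(X_i,O_i)$ are independent copies of $(X,O)$, where $X$ has a nonsingular normal density $p$ and $O$ is drawn from $K(X,\cdot)$.
\item[A2:] An indicator $\Delta$ is a known function of $O$, the vector $X$ can be read from $O$ when $\Delta=1$, and $\Pr(\Delta=1)\ge\alpha$ for a known $\alpha\in(0,1]$.
\item[A3:] For every normal $b$ and every $j\ge1$, the conditional moments of $X$ given $O$ under $b$, up to order $j$, can be computed from $b$ and $O$ in $(2d)^{O(j)}$ operations.
\end{enumerate}
Under missingness at random the conditional law is normal, so A3 follows from the usual recursion for normal moments.

The procedure is affine equivariant, so for Theorems \ref{thm:main} and \ref{thm:eff} we take $p=N(0,I)$. Unsubscripted expectations refer to $p$. The norm in $L^j(p)$ is $\|\cdot\|_j$, and $\|\cdot\|=\|\cdot\|_2$. The empirical average over the part of the sample under discussion is $P_n$. Let $a=\log(2/\alpha)$, and let $c,C$ denote absolute constants that may change between lines.

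Let $\Q$ be the polynomials of degree at most two, and $\Q_0$ those with mean zero. Let $T$ be the orthonormal basis of $\Q_0$ consisting of $x_i$, $(x_i^2-1)/\sqrt2$ and $x_ix_j$ for $i<j$. Its length is $D=d(d+3)/2$. We identify $h\in\Q_0$ with its coefficient vector. For $\|h\|\le1/8$, put
\[
\psi(h)=\log Ee^h,\qquad p_h=p\,e^{h-\psi(h)} .
\]
Then $p_h$ is normal and $\KL(p,p_h)=\psi(h)$.

We use four standard results.
\begin{enumerate}
\item[(R1)] If $h$ has degree $k$ and $j\ge2$, then $\|h\|_j\le(j-1)^{k/2}\|h\|$ (Janson, 1997, Chapter 5).
\item[(R2)] If $0\ne h\in\Q$, then $\Pr(|h|\le t\|h\|)\le Ct^{1/2}$ (Carbery and Wright, 2001).
\item[(R3)] If $\phi$ is 1-Lipschitz, $\phi(0)=0$ and $Y$ is a random vector, then
\[
E\sup_{|v|\le1}|(P_n-E)\phi(v^\top Y)|\le C(E|Y|^2/n)^{1/2}.
\]
This is symmetrization and contraction (Ledoux and Talagrand, 1991, Theorem 4.12).
\item[(R4)] Let $v$ range over a subset of the ball of radius 2 in $\mathbb R^k$ that contains $0$. If $f_0=0$ and $|f_v-f_{v'}|\le M|v-v'|$, then $E\sup_v|(P_n-E)f_v|\le C(kEM^2/n)^{1/2}$ (van der Vaart, 1998, Example 19.7 and Corollary 19.35).
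\end{enumerate}

Apply (R2) with $t$ a small multiple of $\alpha^2$. The event $\{\Delta=1,\ |h|>t\|h\|\}$ then has probability at least $\alpha/2$. Thus, for $c_1$ small enough,
\begin{equation}\label{eq:info}
E(\Delta h^2)\ge\lambda\|h\|^2\qquad(h\in\Q).
\end{equation}
By (R1), a product of two elements of $\Q$ of unit norm has second moment at most 81. Apply Chebyshev's inequality to the empirical Gram matrix in Frobenius norm. Except with probability $Cd^4/(n\lambda^2)$, this gives
\begin{equation}\label{eq:gram}
|(P_n-E)(\Delta hh')|\le(\lambda/2)\|h\|\,\|h'\|\qquad(h,h'\in\Q).
\end{equation}

Put $r=c_2\lambda$. The constants $c_1,c_2,C_1,C_2$ are chosen in that order, in Lemmas \ref{lem:work}, \ref{lem:em}, \ref{lem:init} and \ref{lem:tail} respectively.

\subsection{The Working Density}

Let $L=p/b$, let $\sigma_1,\dots,\sigma_d$ be the eigenvalues of $\Sigma_0$, and put
\[
J=\sum_i\frac{(1-\sigma_i)^2}{\sigma_i}+\mu_0^\top\Sigma_0^{-1}\mu_0 .
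\]

\begin{lem}\label{lem:work}
If \eqref{eq:gram} holds in the first part of the sample, then $c\alpha^2\le\sigma_i\le C\alpha^{-2}$ for all $i$, $J\le C\alpha^{-2}a^2$, and $\|\log L\|\le C\alpha^{-3}$.
\end{lem}

\begin{proof}
Let $Z=E\Delta\ge\alpha$. By \eqref{eq:gram}, $Z/2\le P_n\Delta\le2Z$. Let $h\in\Q_0$ have degree $k$ and norm one. H\"older's inequality and (R1), with $j=2+\log(1/\alpha)$, give
\[
|E\Delta h|\le Z^{1-1/j}\|h\|_j\le CZa^{k/2}.
\]
So the average of $h$ over the complete records is at most $Ca^{k/2}$ in absolute value. Linear $h$ give $|\mu_0|^2\le Ca$. Quadratic $h$ give $\|\Sigma_0+\mu_0\mu_0^\top-I\|_F\le Ca$. Hence $\|\Sigma_0-I\|_F\le Ca$.

For a unit vector $v$, let $h=v^\top(x-\mu_0)$. Since $\Pr(|h|\le Z/4)\le Z/2$, we have $E\Delta h^2\ge Z^3/32$. Also $\|h\|^2\le1+Ca$. For $c_1$ small, \eqref{eq:gram} gives $P_n\Delta h^2\ge Z^3/64$, so $v^\top\Sigma_0v\ge\alpha^2/128$. The bounds on $\sigma_i$ and $J$ follow.

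Finally, $\log L$ is a quadratic polynomial. Its mean is
\[
\tfrac12\sum_i(\sigma_i^{-1}-1+\log\sigma_i)+\tfrac12\mu_0^\top\Sigma_0^{-1}\mu_0\in[0,J/2].
\]
Its variance is $\frac12\|\Sigma_0^{-1}-I\|_F^2+|\Sigma_0^{-1}\mu_0|^2\le J/\min_i\sigma_i$. Since $a^2\le C/\alpha$, the last bound follows.
\end{proof}

\begin{lem}\label{lem:tail}
Under the conclusions of Lemma~\ref{lem:work}, and for $C_2$ large enough, there is a polynomial $w$ of degree at most $m$ with $E_bw^2=1$ and $E_b|L-w^2|\le3\eta$.
\end{lem}

\begin{proof}
Choose coordinates in which $b$ is standard and $p$ has independent components, with means $u_i$ and variances $s_i=1/\sigma_i$. Then $J=\sum_i\{(s_i-1)^2/s_i+u_i^2\}$. Put
\[
t_i=\frac{s_i-1}{s_i+1},\qquad v_i=\frac{u_i}{s_i+1},\qquad \kappa=\min_i\min(s_i,1/s_i).
\]
Then $1-|t_i|\ge\kappa\ge c\alpha^2$.

We compute the Hermite spectrum of $\sqrt L$ by the transform of Bargmann (1961). In one coordinate, let $\gamma_j$ be the orthonormal Hermite coefficients of $\sqrt L$. A Gaussian integral gives
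\[
g(z):=\sum_j\frac{\gamma_jz^j}{\sqrt{j!}}=E_b\big(\sqrt L\,e^{zX-z^2/2}\big)=\gamma_0\exp(tz^2/2+vz).
\]
The functions $z^j/\sqrt{j!}$ are orthonormal when $z$ is standard complex normal. Hence, for $\rho>0$ with $\rho|t|<1$,
\[
\sum_j\gamma_j^2\rho^j=E|g(\sqrt\rho\,z)|^2=\gamma_0^2(1-\rho^2t^2)^{-1/2}\exp\Big(\frac{\rho v^2}{1-\rho t}\Big).
\]

In $d$ dimensions, let $\omega_j$ be the squared $L^2(b)$ norm of the degree $j$ component of $\sqrt L$. Then $\Omega(\rho)=\sum_j\omega_j\rho^j$ is the product of the one-dimensional expressions. So $\Omega(1)=1$ and
\[
(\log\Omega)'(\rho)=\sum_i\Big\{\frac{\rho t_i^2}{1-\rho^2t_i^2}+\frac{v_i^2}{(1-\rho t_i)^2}\Big\},\qquad(\log\Omega)'(1)=J/4 .
\]
For $1\le\rho\le1+\kappa/4$ we have $1-\rho|t_i|\ge\frac34(1-|t_i|)$. Each term is therefore at most twice its value at $\rho=1$, and $\Omega(1+\kappa/4)\le e^{\kappa J/8}$. Since $\log(1+\kappa/4)\ge\kappa/5$,
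\[
\sum_{j>m}\omega_j\le\exp(\kappa J/8-\kappa m/5).
\]
This is at most $\eta^2$ once $m\ge J+10\kappa^{-1}\log(1/\eta)$, which holds for large $C_2$.

Let $w$ be the projection of $\sqrt L$ on polynomials of degree at most $m$, normalized in $L^2(b)$. Then $E_b(\sqrt L-w)^2\le2\eta^2$, and the Cauchy--Schwarz inequality gives $E_b|L-w^2|\le2\sqrt2\,\eta$.
\end{proof}

\subsection{The Initial Estimator}

\begin{lem}\label{lem:init}
For $C_1$ large enough, except with probability $(2d)^{Cm}n^{-1/2}$, the initial estimator equals $p_h$ for some $\|h\|\le r$.
\end{lem}

\begin{proof}
Condition on the first part of the sample, and suppose \eqref{eq:gram} holds there. Put $\Lambda=3\|\log L\|+\log(1/\eta)+2$.

{\it Approximation.} Let $G_*$ be the rank-one matrix with $H^\top G_*H=w^2$, and write $f_*=f_{G_*}$. Since $E_b|f_*-w^2|\le4\eta$, we have $E_b|L-f_*|\le7\eta$. Both $L$ and $f_*$ have mean one under $b$, so $2E_b(L-f_*)_+\le7\eta$.

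On $\{f_*\ge L/2\}$ we have $\log(L/f_*)\le2(L-f_*)_+/L$, and the right side has mean at most $7\eta$ under $p$. The complementary event has probability at most $2E_b(L-f_*)_+\le7\eta$. On it, $\log(L/f_*)\le|\log L|+\log(1/\eta)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:approx}
\KL(p,bf_*)\le7\eta+\Lambda(7\eta)^{1/2}.
\end{equation}

{\it Estimation.} Write
\[
F_G=(\eta+\eta\tr W/N)\{1+\tr(G\tilde W)\},\qquad
\tilde W=\frac{(1-2\eta)W}{\eta+\eta\tr W/N}.
\]
The first factor is free of $G$. Also $\|G\|_F\le1$ and $\|\tilde W\|_F\le\tr\tilde W\le N/\eta$. Apply (R3) with $\phi(u)=\log(1+u_+)$, and then Markov's inequality. Except with probability $CN\eta^{-2}n^{-1/2}$,
\[
\sup_G\big|(P_n-E)\log\{1+\tr(G\tilde W)\}\big|\le\eta .
\]
On this event $E\log(F_{G_*}/F_{\hat G})\le3\eta$. Condition now on the second part as well.

Let $\xi=F_{\hat G}(O)/E_b(L\mid O)$ and $\tau=-E\log\xi$. By \eqref{eq:lr}, $\tau$ is the Kullback--Leibler divergence between the laws of $O$ under $p$ and under $\hat q$. Passing through $K$ cannot increase a divergence, so \eqref{eq:approx} gives
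\[
\tau\le10\eta+\Lambda(7\eta)^{1/2}\le C\Lambda\eta^{1/2},
\]
which is at most one for large $C_1$. By Pinsker's inequality, $E(\log\xi)_+\le E(\xi-1)_+\le(\tau/2)^{1/2}$. Hence $E|\log\xi|\le\tau+(2\tau)^{1/2}$.

Put $y=\log\{\hat q(X)/p(X)\}$. On complete records $\log\xi=y$, so $E\Delta|y|\le C\tau^{1/2}$.

{\it Regression.} We have $y_+^4\le5e^y$ and $Ee^y=1$. We also have $y_-\le|\log L|+\log(1/\eta)$. With (R1), these give $\|y\|_4\le\Lambda$. By H\"older's inequality,
\[
E\Delta y^2\le(E\Delta|y|)^{2/3}\Lambda^{4/3}\le C\Lambda^2\eta^{1/6}.
\]
In the third part, $P_n\Delta y^2\le E\Delta y^2+\eta$ except with probability $C\Lambda^4/(n\eta^2)$. Suppose that \eqref{eq:gram} also holds there. Since $\log p\in\Q$, the polynomial $\hat k-\log p$ is the least squares projection of $y$ on $\Q$. By \eqref{eq:info} and \eqref{eq:gram},
\[
\frac\lambda2\|\hat k-\log p\|^2\le P_n\Delta(\hat k-\log p)^2\le P_n\Delta y^2\le C\Lambda^2\eta^{1/6}.
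\]
Now $\Lambda\le C\alpha^{-3}+C_1a$ and $\eta=(\alpha/2)^{C_1}$. A large absolute $C_1$ therefore makes the right side at most $\lambda r^2/2$ for all $\alpha$. Take $h$ to be $\hat k-\log p$ minus its mean.

The failure probabilities have the stated total because $N\le(2d)^m$, and $1/\eta$, $1/\lambda$ and $\Lambda$ are at most $2^{Cm}$.
\end{proof}

\subsection{The Iteration}

From here on, $P_n$ averages over the whole sample, and a subscript $h$ refers to $p_h$. Put
\[
A_n(h)=P_n\log E(e^h\mid O),\qquad U_n=P_nE(T\mid O),\qquad \I=\Var\{E(T\mid O)\}.
\]
By \eqref{eq:lr}, the average log-likelihood ratio is $A_n-\psi$. Its score at zero is $U_n$, and $\I$ is the Fisher information. On complete records $E(T\mid O)=T$, so \eqref{eq:info} gives $\lambda I\preceq\I\preceq I$.

\begin{lem}\label{lem:em}
For $c_2$ small enough, except with probability $Cd^4\lambda^{-4}n^{-1/2}$, the map \eqref{eq:em} sends $\{p_h:\|h\|\le r\}$ into itself and is a contraction in $h$ with factor $1-\lambda/2$. Its fixed point $\hat h$ satisfies $\lambda\|\hat h\|^2\le4U_n^\top\I^{-1}U_n$.
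\end{lem}

\begin{proof}
For $g\in\Q_0$ of norm one,
\[
g^\top\nabla^2\psi(h)g=\Var_h(g),\qquad g^\top\nabla^2A_n(h)g=P_n\Var_h(g\mid O).
\]

{\it Population bounds.} Suppose that $\|Y\|_j\le2j\epsilon$ for all $j\ge2$, with $\epsilon$ below a small absolute constant. Expanding the exponential gives $\|e^Y-1\|\le\sum_{k\ge1}(4k\epsilon)^k/k!\le C\epsilon$. By (R1), this applies with $\epsilon=\|h\|$ both to $h$ and to $\tilde h=h-E(h\mid O)$. The first case and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:psi}
\|\nabla^2\psi(h)-I\|_{\rm op}\le C\|h\|.
\end{equation}
Let $\tilde g=g-E(g\mid O)$. Since $E(e^{\tilde h}\mid O)\ge1$, we have $\Var_h(g\mid O)\le E(\tilde g^2e^{\tilde h}\mid O)$. Therefore
\begin{equation}\label{eq:pop}
E\Var_h(g\mid O)\le E\tilde g^2+\|\tilde g\|_4^2\,\|e^{\tilde h}-1\|\le1-g^\top\I g+C\|h\|.
\end{equation}

{\it Uniformity.} Let $R=|T(X)|=\{(|X|^4+d)/2\}^{1/2}$ and $V=E(e^{R/4}\mid O)$. Then $V\ge1$ and $EV\le e^d$. For $\|h\|\le1/8$ we have $|h|\le R/8$, so by Jensen's inequality
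\[
E_h(e^{R/8}\mid O)\le E(e^{R/8+h}\mid O)\,E(e^{-h}\mid O)\le V^2 .
\]
The function $(2+\log u)^3$ is concave for $u\ge1$, so $E_h(R^3\mid O)\le C(1+\log V)^3$.

The derivatives of $\Var_h(g\mid O)$ in $g$ and $h$ are second and third conditional cumulants. On $\{\|h\|\le1/8,\ \|g\|\le1\}$, this function is therefore Lipschitz with constant $M=C(1+\log V)^3$. Since $\Pr(\log V>d+t)\le e^{-t}$, we have $EM^2\le Cd^6$. By (R4),
\begin{equation}\label{eq:unif}
E\sup_{h,g}|(P_n-E)\Var_h(g\mid O)|\le Cd^4n^{-1/2}.
\end{equation}
Also $E|U_n|^2\le D/n$. Outside an event of the stated probability, the supremum in \eqref{eq:unif} is at most $\lambda/8$ and $|U_n|\le\lambda r/2$.

{\it Contraction.} Choose $c_2$ so that the terms $C\|h\|$ in \eqref{eq:psi} and \eqref{eq:pop} are at most $\lambda/8$ on the ball $\|h\|\le r$. On this ball,
\begin{equation}\label{eq:hess}
0\preceq\nabla^2A_n\preceq(1-3\lambda/4)I,\qquad \nabla^2(\psi-A_n)\succeq\I-(3\lambda/8)I\succeq\I/2 .
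\end{equation}
The update \eqref{eq:em} from $p_h$ is the normal density under which $T$ has mean $\nabla A_n(h)$. We have
\[
|\nabla A_n(h)|\le|U_n|+(1-3\lambda/4)r\le(1-\lambda/4)r .
\]
By \eqref{eq:psi} and $\nabla\psi(0)=0$, the map $k\mapsto k-\nabla\psi(k)+\nabla A_n(h)$ is a contraction of the ball into itself. Its fixed point $h'$ solves $\nabla\psi(h')=\nabla A_n(h)$, so the update is $p_{h'}$. For two starting points,
\[
(1-\lambda/8)\|h_1'-h_2'\|\le|\nabla A_n(h_1)-\nabla A_n(h_2)|\le(1-3\lambda/4)\|h_1-h_2\|,
\]
which gives the factor $1-\lambda/2$.

At the fixed point, $\nabla(A_n-\psi)(\hat h)=0$. Integrating \eqref{eq:hess} from $0$ to $\hat h$ gives $U_n^\top\hat h\ge\hat h^\top\I\hat h/2$. Hence $\lambda\|\hat h\|^2\le\hat h^\top\I\hat h\le4U_n^\top\I^{-1}U_n$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

For the stated $n$, the events in Lemmas \ref{lem:init} and \ref{lem:em} hold together with probability at least $1-\delta/2$. On them, $\hat p=p_h$ with $\|h-\hat h\|\le2r/n\le1/n$. Since $E(U_n^\top\I^{-1}U_n)=D/n$, Markov's inequality gives $\|\hat h\|^2\le8D/(\lambda\delta n)$ outside a further event of probability $\delta/2$. By \eqref{eq:psi}, $\KL(p,\hat p)=\psi(h)\le\|h\|^2$. This proves the error bound.

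By A3, each matrix $W(O_i)$ costs $(2d)^{O(m)}$ operations. The objective in Step~2 is concave and $(N/\eta)$-Lipschitz on a convex set of diameter at most 2. Projected gradient ascent reaches accuracy $\eta$ in $O(N^2/\eta^4)$ steps, each needing one eigendecomposition. Steps 1 and 3, and each iteration of Step~4, cost $n\,\mathrm{poly}(d)$ operations. \qed

\subsection{Proof of Theorem \ref{thm:eff}}

The events in Lemmas \ref{lem:init} and \ref{lem:em} have probability tending to one, and $\hat h=O_p(n^{-1/2})$. The function $E\Var_h(g\mid O)$ is Lipschitz in $h$, and at $h=0$ it equals $g^\top(I-\I)g$. By \eqref{eq:psi} and \eqref{eq:unif}, $\nabla^2(\psi-A_n)$ therefore converges in probability to $\I$, uniformly on the segment from $0$ to $\hat h$. The score equation gives
\[
n^{1/2}\hat h=\I^{-1}n^{1/2}U_n+o_p(1),
\]
which converges to $N(0,\I^{-1})$. The output of Step~4 is within $1/n$ of $\hat h$. The delta method completes the proof, since $(\mu,\Sigma)$ is a smooth reparametrization of $h$. \qed

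\subsection{Proof of Theorem \ref{thm:hard}}

Valiant and Vazirani (1986) showed that $\mathrm{NP}=\mathrm{RP}$ if a randomized polynomial-time algorithm finds the satisfying input of every Boolean circuit that has exactly one.

{\it Equations.} Given such a circuit, assign to every wire two binary variables with $y+\bar y=1$. A negation with input $y_1$ and output $y$ is the equation $y+y_1=1$. A conjunction with inputs $y_1,y_2$ and output $y$ is, with three new binary variables,
\[
y+v_1+v_2+v_3=1,\qquad \bar y_1+y+v_1=1,\qquad \bar y_2+y+v_2=1.
\]
The inputs of each gate determine its other variables uniquely and correctly. Set the output wire equal to 1. We obtain a system of equations $\sum_{j\in B}z_j=1$, with $|B|\le4$, that has exactly one solution $z\in\{0,1\}^k$.

{\it Mechanism.} Let $d=k+1$. Let $X_0,\dots,X_k$ be independent centered normal variables, with variance 1 for $X_0$ and $1+3z_j$ for $X_j$. The mechanism chooses uniformly among $M_0\le Cd^4$ partitions, which reveal respectively
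\begin{enumerate}
\item[(a)] the sign of $X_j$, for $0\le j\le k$;
\item[(b)] whether $X_0\le1$;
\item[(c)] the signs of $X_i$ and $X_j$, for $0\le i<j\le k$;
\item[(d)] the signs of $X_0+X_j$ and $X_0+X_j/2$, for $1\le j\le k$;
\item[(e)] whether $\sum_{j\in B}X_j\le1$, for each equation $B$.
\end{enumerate}
Distinct partitions have no cell in common.

A centered normal pair with correlation $\rho$ falls in the positive quadrant with probability $1/4+\arcsin(\rho)/(2\pi)$. When $X_j$ has variance $t$, the pair in (d) has correlation
\[
\rho(t)=\Big(1-\frac1{t+5+4/t}\Big)^{1/2},
\]
and $\rho(1)=\rho(4)=3/\sqrt{10}$. The sum in (e) has variance $|B|+3$. Thus every cell probability is known without knowing $z$. Records can be simulated in polynomial time with exponentially small error.

{\it Information preservation.} Let $q$ be a normal density whose cell probabilities are all within $\zeta\le\zeta_0$ of those under $p$, where $\zeta_0$ is a small absolute constant. All constants implied below are absolute.

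By (a), each coordinate has standardized mean $O(\zeta)$ under $q$. By (b), the variance of $X_0$ is $1+O(\zeta)$. By (c), all correlations are $O(\zeta)$. Let $t_j$ be the variance of $X_j$ under $q$. Whatever its value, the pair in (d) has standardized means $O(\zeta)$ and correlation $\rho(t_j)+O(\zeta)$. Hence $\rho(t_j)=3/\sqrt{10}+O(\zeta)$.

The equation $\rho(t)=3/\sqrt{10}$ has only the simple roots 1 and 4, and $\rho(t)\to1$ as $t\to0$ or $t\to\infty$. So $t_j=1+3z_j'+O(\zeta)$ for some $z_j'\in\{0,1\}$. The sum in (e) then has mean $O(\zeta)$ and variance $|B|+3\sum_{j\in B}z_j'+O(\zeta)$. For small $\zeta_0$ this forces $\sum_{j\in B}z_j'=1$, and therefore $z'=z$. All entries of the mean and covariance of $q$ are thus within $O(\zeta)$ of the truth, and $\TV(p,q)\le Cd\zeta$.

Now let $q$ be any normal density, and let the laws of $O$ under $p$ and $q$ be at total variation distance $\epsilon$. Each cell probability differs by at most $M_0\epsilon$. If $M_0\epsilon\le\zeta_0$, then $\TV(p,q)\le CdM_0\epsilon$. Otherwise $\TV(p,q)\le1\le M_0\epsilon/\zeta_0$. The mechanism is therefore $\beta$-information preserving with $\beta=cd^{-5}$.

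{\it Decoding.} The probability of $\{|X_j|\le1\}$ exceeds $0.68$ if $z_j=0$ and is below $0.39$ if $z_j=1$. A normal density within total variation distance $1/10$ of $p$ therefore reveals $z$. An algorithm as in the theorem would find the satisfying input in polynomial time. \qed

\section*{References}
\small
\begin{list}{}{\setlength{\leftmargin}{1.5em}\setlength{\itemindent}{-1.5em}\setlength{\itemsep}{0pt}}
\item Anderson, T. W. (1957). Maximum likelihood estimates for a multivariate normal distribution when some observations are missing. \emph{J. Amer. Statist. Assoc.} \textbf{52}, 200--203.
\item Balakrishnan, S., Wainwright, M. J., and Yu, B. (2017). Statistical guarantees for the EM algorithm: From population to sample-based analysis. \emph{Ann. Statist.} \textbf{45}, 77--120.
\item Bargmann, V. (1961). On a Hilbert space of analytic functions and an associated integral transform. \emph{Comm. Pure Appl. Math.} \textbf{14}, 187--214.
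\item Bhattacharyya, A., Daskalakis, C., Gouleakis, T., and Wang, Y. (2025). Learning high-dimensional Gaussians from censored data. \emph{AISTATS}.
\item Buckley, J. and James, I. (1979). Linear regression with censored data. \emph{Biometrika} \textbf{66}, 429--436.
\item Carbery, A. and Wright, J. (2001). Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\mathbb R^n$. \emph{Math. Res. Lett.} \textbf{8}, 233--248.
\item Chiou, S. H., Kim, J., and Yan, J. (2012). Semiparametric multivariate accelerated failure time model with generalized estimating equations. arXiv:1204.0285.
\item Daskalakis, C., Gouleakis, T., Tzamos, C., and Zampetakis, M. (2018). Efficient statistics, in high dimensions, from truncated samples. \emph{FOCS}.
\item Dempster, A. P., Laird, N. M., and Rubin, D. B. (1977). Maximum likelihood from incomplete data via the EM algorithm. \emph{J. Roy. Statist. Soc. B} \textbf{39}, 1--38.
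\item Fotakis, D., Kalavasis, A., Kontonis, V., and Tzamos, C. (2021). Efficient algorithms for learning from coarse labels. \emph{COLT}.
\item Gallant, A. R. and Nychka, D. W. (1987). Semi-nonparametric maximum likelihood estimation. \emph{Econometrica} \textbf{55}, 363--390.
\item Gill, R. D., van der Laan, M. J., and Robins, J. M. (1997). Coarsening at random: Characterizations, conjectures, counter-examples. \emph{Proceedings of the First Seattle Symposium in Biostatistics}. Springer.
\item Heitjan, D. F. and Rubin, D. B. (1991). Ignorability and coarse data. \emph{Ann. Statist.} \textbf{19}, 2244--2253.
\item Janson, S. (1997). \emph{Gaussian Hilbert Spaces}. Cambridge University Press.
\item Jin, Z., Lin, D. Y., and Ying, Z. (2006). On least-squares regression with censored data. \emph{Biometrika} \textbf{93}, 147--161.
\item Kalavasis, A., Mehrotra, A., and Zhou, F. (2025). Can SGD select good fishermen? Local convergence under self-selection biases and beyond. arXiv:2504.07133.
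\item Kalavasis, A., Mehrotra, A., Zampetakis, M., Zhou, F., and Zhu, Z. (2026). Mean estimation from coarse data: Characterizations and efficient algorithms. \emph{ICLR}.
\item Kontonis, V., Tzamos, C., and Zampetakis, M. (2019). Efficient truncated statistics with unknown truncation. \emph{FOCS}.
\item Ledoux, M. and Talagrand, M. (1991). \emph{Probability in Banach Spaces}. Springer.
\item Lee, J. H., Mehrotra, A., and Zampetakis, M. (2024). Efficient statistics with unknown truncation, polynomial time algorithms, beyond Gaussians. \emph{FOCS}.
\item Liu, H., Sridharan, D. N., Steurer, D., and Wiedmer, M. (2026). Fast algorithms for learning a Gaussian under halfspace truncation with optimal sample complexity. arXiv:2606.27298.
\item Lounici, K. (2014). High-dimensional covariance matrix estimation with missing observations. \emph{Bernoulli} \textbf{20}, 1029--1058.
\item Marteau-Ferey, U., Bach, F., and Rudi, A. (2020). Non-parametric models for non-negative functions. \emph{NeurIPS}.
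\item Murray, G. D. (1977). Discussion of the paper by Dempster, Laird and Rubin. \emph{J. Roy. Statist. Soc. B} \textbf{39}, 27--28.
\item Robins, J. M., Rotnitzky, A., and Zhao, L. P. (1994). Estimation of regression coefficients when some regressors are not always observed. \emph{J. Amer. Statist. Assoc.} \textbf{89}, 846--866.
\item Rubin, D. B. (1976). Inference and missing data. \emph{Biometrika} \textbf{63}, 581--592.
\item Sun, B. and Tchetgen Tchetgen, E. J. (2018). On inverse probability weighting for nonmonotone missing at random data. \emph{J. Amer. Statist. Assoc.} \textbf{113}, 369--379.
\item Valiant, L. G. and Vazirani, V. V. (1986). NP is as easy as detecting unique solutions. \emph{Theoret. Comput. Sci.} \textbf{47}, 85--93.
\item van der Vaart, A. W. (1998). \emph{Asymptotic Statistics}. Cambridge University Press.
\end{list}

\end{document}
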